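# The vortex map minimises every isotropic convex energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension $n\ge 2$, the map $x/|x|$ minimises $\int W(\mathrm Du)$ among maps from the unit ball to the unit sphere that equal the identity on the boundary. Here $W$ is any convex integrand depending only on the singular values of $\mathrm Du$. Non-decreasing radial weights are allowed, and the minimiser is unique under a mild non-degeneracy condition. In particular, $x/|x|$ is the unique minimiser of the $p$-energy for every real $p\in[1,n)$. The proof carries the ball merging construction for linearly growing integrands from the plane to higher dimensions, with sets of finite perimeter in place of discs. An index argument shows that the expansion of these sets never stalls.

**Contents.** 1. Introduction. 2. Integrands and admissible mappings. 3. A topological obstruction. 4. Lower bounds. 5. Universality of the vortex map.

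## 1. Introduction

Let $n\ge2$, let $\mathbb B\subset\mathbb R^n$ be the open unit ball, and consider the class
$$
\mathcal A=\{u\in \mathrm W^{1,1}(\mathbb B;\mathbb S^{n-1}) : u|_{\partial\mathbb B}=\mathrm{id}\}.
$$
The boundary condition forces every element of $\mathcal A$ to be singular. The most symmetric element is the *vortex map* $u_{\mathrm V}(x)=x/|x|$. Given an integrand $W$, we ask whether $u_{\mathrm V}$ solves
$$
\inf\Big\{\int_{\mathbb B}W(\mathrm Du)\,\mathrm dx : u\in\mathcal A\Big\}. \tag{1.1}
$$

This question is classical for $W(A)=|A|^p$ with $1\le p<n$, where $|A|$ is the Frobenius norm. For $p=2$ the answer is positive by work of Jäger and Kaul [19] for $n\ge7$, of Brezis, Coron and Lieb [5] for $n=3$, and of Lin [21] for all $n\geq3$. Integer exponents were treated by Coron and Gulliver [8] and by Avellaneda and Lin [1]. The range $n-1<p<n$ is due to Hardt, Lin and Wang [13], and the range $2\le p\le n-2\sqrt{n-1}$ to Wang [25].

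Hong [14] published a proof for $1<p\le n-1$ which passes through Dirichlet energies with singular weights. Bourgoin [3] later showed that $u_{\mathrm V}$ fails to minimise some of these weighted energies, and we know of no complete treatment of all non-integer exponents. More recently, minimality of the radial vortex has been established for the Ginzburg–Landau energy [7, 16] and for constraint maps [9]. In both cases the gradient term is quadratic.

In another direction, Irving and Van Vaerenbergh [17] showed that the planar vortex map is *asymptotically universal*: it is the limit of almost minimisers of (1.1) along a large class of convex integrands converging to the Dirichlet integrand. We show that an exact form of universality holds in every dimension. We call a convex integrand *isotropic* if it depends only on the singular values $\sigma_i$ of its argument (Definition 2.1). Examples are

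- (a) $W(A)=|A|^p$ with $p\ge1$ (the $p$-energy),
- (b) $W(A)=\sqrt{1+|A|^2}$ (area type),
- (c) $W(A)=(|A|-\kappa)_+$ with $\kappa\ge0$ (total variation above a threshold),
- (d) $W(A)=\sum_i\sigma_i^p$ with $p\ge 1$ (Schatten energies).

For (a) we obtain the following.

**Theorem 1.1.** *Let $n\ge2$ and $1\le p<n$. Every $u\in\mathcal A$ satisfies*
$$
\int_{\mathbb B}|\mathrm Du|^p\,\mathrm dx\ \ge\ \frac{(n-1)^{p/2}}{n-p}\,\mathcal H^{n-1}(\mathbb S^{n-1}),
$$
*with equality if and only if $u=u_{\mathrm V}$.*

This is a special case of our main result, in which $\Pi=\operatorname{diag}(1,\dots,1,0)$.

**Theorem 1.2.** *Let $n\ge2$, let $W$ be an isotropic convex integrand, and let $\theta\colon[0,1)\to[0,\infty)$ be non-decreasing. Then every $u\in\mathcal A$ satisfies*
$$
\int_{\mathbb B}\theta(|x|)\,W(\mathrm Du)\,\mathrm dx\ \ge\ \int_{\mathbb B}\theta(|x|)\,W(\mathrm Du_{\mathrm V})\,\mathrm dx. \tag{1.2}
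$$
*If the right-hand side is finite, $\theta>0$ on $(0,1)$ and $W(\Pi)>W(0)$, then equality holds only for $u=u_{\mathrm V}$.*

No growth, smoothness or homogeneity is required of $W$. For $n\ge 3$ we are not aware of an earlier result for (b), or for (c) with a general threshold. Increasing weights were considered in [3] for integer powers, and the counterexamples there show that monotonicity of $\theta$ cannot simply be dropped. Some non-degeneracy is needed for uniqueness: in (c) with $\kappa>\sqrt{n-1}$, small perturbations of $u_{\mathrm V}$ near $\partial\mathbb B$ cost nothing.

Theorem 1.2 rests on one family of inequalities with linear growth. We write $|A|_1=\sum_i\sigma_i$ for the trace norm, so that $|\mathrm Du_{\mathrm V}|_1=(n-1)/|x|$, and $\mathbb B_r$ for the ball of radius $r$ centred at the origin.

**Theorem 1.3.** *For every $u\in\mathcal A$, $\kappa\ge0$ and $0\le r<1$,*
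$$
\int_{\mathbb B\setminus\mathbb B_r}\big(|\mathrm Du|_1-\kappa\big)_+\,\mathrm dx\ \ge\ \int_{\mathbb B\setminus\mathbb B_r}\Big(\frac{n-1}{|x|}-\kappa\Big)_+\mathrm dx .
$$

Our starting point is the key idea of [17, §4.2]: the ball merging construction of Jerrard [18] and Sandier [24] gives exact lower bounds for general convex integrands, including linearly growing ones. For maps into $\mathbb S^1$ of degree one and the integrand $|\mathrm Du|$, it produces disjoint discs covering the singularities, with prescribed sum of radii, such that
$$
\int_{E}|\mathrm Du|\,\mathrm dx\ \ge\ \operatorname{Per}(E),\qquad E=\text{the union of the discs}. \tag{1.3}
$$
In the plane, Theorem 1.3 follows from this kind of estimate and the isoperimetric inequality. For $n\ge3$, the lower bound on individual spheres that drives the construction is false. Indeed, a map $\gamma\colon\mathbb S^{n-1}\to\mathbb S^{n-1}$ of degree one concentrated in a cap of radius $\tau$ can have $\int|\mathrm D\gamma|$ of order $\tau^{n-2}$.

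*Innovations.* We show that (1.3) survives in every dimension, with the trace norm, once the expanding sets may have any shape (Proposition 4.1). Perimeter replaces the sum of radii, and expansion and merging are carried out together by a minimisation under a volume constraint. If the expansion stalled, the boundary of the set would have mean curvature larger than $|\mathrm Du|_1$. Proposition 3.1 rules this out.

The tools for these two steps come from geometry and are not ours. The minimisation is of the type of Gromov's $\mu$-bubbles [11] and of the minimising hulls of Huisken and Ilmanen [15]. Proposition 3.1 is a non-smooth version of the mean curvature comparison of Gromov [11] and Lott [22], in the trace-norm form used by Brendle [4]. We prove it in full, using Witten's deformation [26] with a potential depending on a distance function, as in the work of Cecchini and Zeidler [6]. What is new is the use of this comparison as the growth mechanism of a merging construction, and the resulting solution of (1.1).

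*Future directions.* Our lower bound detects that the degree is non-zero, but it does not count the degree. It would be interesting to know whether a version proportional to the degree holds for $n\geq 3$, as it does in the plane. Integrands of Oseen–Frank type are not isotropic in our sense and are not covered.

*Structure of the paper.* Section 2 reduces general integrands to truncated trace norms, and general maps to maps with finitely many singularities. Section 3 contains the topological obstruction. Section 4 contains the merging construction and the proof of Theorem 1.3. Theorems 1.1 and 1.2 are proved in Section 5, together with some consequences.

## 2. Integrands and admissible mappings

### 2.1. Assumptions

Every $A\in\mathbb R^{n\times n}$ has a singular value decomposition
$$
A=\sum_{i=1}^n\sigma_i\,\eta_i\otimes\xi_i, \tag{2.1}
$$
where $\sigma_i\ge0$, the families $(\xi_i)$ and $(\eta_i)$ are orthonormal bases, and $A\xi_i=\sigma_i\eta_i$. The quantity $|A|_1=\sum_i\sigma_i$ is a norm, and $|\eta\otimes\xi|_1=|\eta||\xi|$.

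**Definition 2.1.** An *isotropic convex integrand* is a convex function $W\colon\mathbb R^{n\times n}\to[0,\infty)$ such that $W(QAR)=W(A)$ for all $Q,R\in O(n)$.

This includes $W(A)=f(|A|)$ and $W(A)=f(|A|_1)$ for every convex non-decreasing $f\colon[0,\infty)\to[0,\infty)$.

### 2.2. Convexity properties

**Lemma 2.2.** *For every isotropic convex integrand $W$ there is a non-negative Radon measure $\nu$ on $[0,\infty)$ such that, whenever $\det A=0$,*
$$
W(A)\ge W(0)+\int_{[0,\infty)}(|A|_1-\kappa)_+\,\mathrm d\nu(\kappa). \tag{2.2}
$$
*Equality holds if $A$ is a non-negative multiple of an orthogonal projection of rank $n-1$. Moreover,*
$$
\nu([0,n-1])\ge\frac{W(\Pi)-W(0)}{n-1}. \tag{2.3}
$$

*Proof of Lemma 2.2.* The function $f(t)=W\big(\frac{t}{n-1}\Pi\big)$ is convex and even, hence non-decreasing on $[0,\infty)$. Let $\nu$ be the measure with $\nu([0,t])=f'_+(t)$ for $t\geq0$. Then $f(t)=f(0)+\int(t-\kappa)_+\,\mathrm d\nu(\kappa)$, and (2.3) follows from convexity.

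If $\det A=0$, then $W(A)=W(\operatorname{diag}(\sigma_1,\dots,\sigma_{n-1},0))$ after relabelling. This value is unchanged by cyclic permutations of $\sigma_1,\dots,\sigma_{n-1}$. Averaging over them and using convexity gives $W(A)\ge f(|A|_1)$, with equality if $\sigma_1=\dots=\sigma_{n-1}$. ∎

For $u\in\mathcal A$ we have $u^{\mathsf T}\mathrm Du=0$ almost everywhere, so (2.2) applies to $\mathrm Du$. It is an equality for $\mathrm Du_{\mathrm V}=|x|^{-1}(I-u_{\mathrm V}\otimes u_{\mathrm V})$.

### 2.3. Mappings with finitely many singularities

We always extend $u\in\mathcal A$ by $u_{\mathrm V}$ outside $\mathbb B$. The extension lies in $\mathrm W^{1,1}_{\mathrm{loc}}(\mathbb R^n;\mathbb S^{n-1})$.

**Definition 2.3.** The class $\mathcal R$ consists of the maps $u\in\mathrm W^{1,1}_{\mathrm{loc}}(\mathbb R^n;\mathbb S^{n-1})$ which equal $u_{\mathrm V}$ outside a compact set and are of class $\mathrm C^1$ outside a non-empty finite set $S$. We call $S$ the *singular set* of $u$.

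**Lemma 2.4.** *For every $u\in\mathcal A$ there are $u_j\in\mathcal R$ such that $u_j=u_{\mathrm V}$ outside $\mathbb B_2$ and $\mathrm Du_j\to\mathrm Du$ in $\mathrm L^1(\mathbb B_2)$.*

This is the projection argument of [12, 2]. We recall it in order to keep track of the boundary values.

*Proof of Lemma 2.4.* Mollify $u$ and interpolate back to $u_{\mathrm V}$ with a cut-off in $\mathbb B_2\setminus\mathbb B_{3/2}$. This gives smooth maps $v_j$ with $|v_j|\le1$ and $v_j=u_{\mathrm V}$ outside $\mathbb B_2$, such that $v_j\to u$ in $\mathrm W^{1,1}(\mathbb B_2)$ and almost everywhere. The sets $Z_j=\{|v_j|\le1/2\}$ satisfy $\mathcal L^n(Z_j)\to0$, so $\int_{Z_j}(|\mathrm Dv_j|+|\mathrm Du|)\to0$.

For $a\in\mathbb B_{1/4}$ and $y\ne a$, let $\pi_a(y)$ be the point where the ray from $a$ through $y$ meets $\mathbb S^{n-1}$. Then $\pi_a$ is smooth, it fixes $\mathbb S^{n-1}$ pointwise, and $|\mathrm D\pi_a(y)|\le C/|y-a|$. Since $n\ge2$, Fubini's theorem gives
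$$
\int_{\mathbb B_{1/4}}\int_{Z_j}|\mathrm D(\pi_a\circ v_j)|\,\mathrm dx\,\mathrm da\le C\int_{Z_j}|\mathrm Dv_j|\,\mathrm dx\to0 .
$$
By Sard's theorem we can choose regular values $a_j\in\mathbb B_{1/4}$ of $v_j$ such that $u_j=\pi_{a_j}\circ v_j$ satisfies $\int_{Z_j}|\mathrm Du_j|\to0$. The set $v_j^{-1}(a_j)$ is finite, and $|\mathrm Du_j(x)|\le C_j/|x-b|$ near each of its points $b$. Hence $u_j\in\mathcal R$.

On $\{1/2\le|y|\le1\}$, the maps $\mathrm D\pi_a$ are bounded and Lipschitz, uniformly in $a$. Also $\mathrm D\pi_a(u)\mathrm Du=\mathrm Du$. Therefore, outside $Z_j$,
$$
|\mathrm Du_j-\mathrm Du|\le C|\mathrm Dv_j-\mathrm Du|+C|v_j-u|\,|\mathrm Du|,
$$
and the right-hand side tends to zero in $\mathrm L^1(\mathbb B_2)$. ∎

## 3. A topological obstruction

In this section we show that no open set containing the singularities of $u$ can have a boundary whose mean curvature exceeds $|\mathrm Du|_1$. Mean curvature is expressed through the distance function, so no regularity of the boundary is needed.

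**Proposition 3.1.** *Let $u\in\mathcal R$ have singular set $S$, let $G\supset S$ be bounded and open, and put $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus G)$. There are no $\varepsilon,\delta>0$ such that $d>4\delta$ on $S$ and*
$$
-\Delta d\ge|\mathrm Du|_1+\varepsilon\quad\text{in the sense of distributions in }\{0<d<4\delta\}. \tag{3.1}
$$

### 3.1. A spectral inequality

The topology enters only through the following lemma.

**Lemma 3.2.** *Let $V\colon\mathbb R^n\to\mathbb R^n$ be Lipschitz, with $V(x)=x$ outside a compact set. There is a non-zero $w\in\mathrm W^{1,2}(\mathbb R^n)$ with $w\geq0$ and $|x|w\in\mathrm L^2(\mathbb R^n)$ such that*
$$
\int_{\mathbb R^n}|\nabla w|^2+|V|^2w^2\,\mathrm dx\le\int_{\mathbb R^n}|\mathrm DV|_1\,w^2\,\mathrm dx. \tag{3.2}
$$

*Proof of Lemma 3.2.* On the exterior algebra $\Lambda^*\mathbb R^n$, with its Euclidean structure, define for $\xi\in\mathbb R^n$
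$$
c(\xi)=\xi\wedge{}-\iota_\xi,\qquad\hat c(\xi)=\xi\wedge{}+\iota_\xi .
$$
The operator $c(\xi)$ is skew-symmetric, $\hat c(\xi)$ is symmetric, and
$$
c(\xi)^2=-|\xi|^2,\qquad\hat c(\xi)^2=|\xi|^2,\qquad c(\xi)\hat c(\eta)=-\hat c(\eta)c(\xi).
$$
Let $\mathcal X$ be the Hilbert space of $\psi\in\mathrm W^{1,2}(\mathbb R^n;\Lambda^*\mathbb R^n)$ with $|x|\psi\in\mathrm L^2$. It embeds compactly in $\mathrm L^2$, and $\mathrm C_c^\infty$ is dense in it. For $\psi\in\mathcal X$ put
$$
\mathcal D_V\psi=\sum_{i=1}^nc(e_i)\partial_i\psi+\hat c(V)\psi .
$$
This operator exchanges forms of even and odd degree. Integrating by parts, first for $\psi\in\mathrm C_c^\infty$ and then by density, we find
$$
\int_{\mathbb R^n}|\mathcal D_V\psi|^2\,\mathrm dx=\int_{\mathbb R^n}|\mathrm D\psi|^2+|V|^2|\psi|^2+\langle T(\mathrm DV)\psi,\psi\rangle\,\mathrm dx, \tag{3.3}
$$
where $T(A)=\sum_ic(e_i)\hat c(Ae_i)$. In the notation of (2.1), $T(A)=\sum_i\sigma_i\,c(\xi_i)\hat c(\eta_i)$. Each $c(\xi_i)\hat c(\eta_i)$ is an isometry, so
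$$
|\langle T(A)\psi,\psi\rangle|\le|A|_1|\psi|^2. \tag{3.4}
$$

Consider first $V=\mathrm{id}$. On forms of degree $k$ we have $T(I)=2k-n$, and hence
$$
\mathcal D_{\mathrm{id}}^2=-\Delta+|x|^2-n+2k .
$$
The harmonic oscillator $-\Delta+|x|^2$ has an orthonormal eigenbasis of Hermite functions, and its lowest eigenvalue $n$ is simple. Thus the eigenspaces of $\mathcal D_{\mathrm{id}}^2$ are finite-dimensional, are preserved by $\mathcal D_{\mathrm{id}}$, and span a dense subspace. Together with (3.3), this shows that $\mathcal D_{\mathrm{id}}$ is self-adjoint on $\mathcal X$ with compact resolvent. Its kernel is spanned by the $0$-form $e^{-|x|^2/2}$. Therefore
$$
\mathcal D_{\mathrm{id}}\colon\mathcal X^{\mathrm{even}}\to\mathrm L^2(\mathbb R^n;\Lambda^{\mathrm{odd}}\mathbb R^n)
$$
is a Fredholm operator of index $1$.

For general $V$, the difference $\mathcal D_V-\mathcal D_{\mathrm{id}}=\hat c(V-\mathrm{id})$ is bounded on $\mathrm L^2$, hence compact from $\mathcal X$ to $\mathrm L^2$. So $\mathcal D_V$ also has index $1$ on even forms, and there is $\psi\in\mathcal X\setminus\{0\}$ with $\mathcal D_V\psi=0$. By (3.3), (3.4) and the inequality $|\nabla|\psi||\le|\mathrm D\psi|$, the function $w=|\psi|$ satisfies (3.2). ∎

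### 3.2. Proof of the obstruction

*Proof of Proposition 3.1.* Suppose that such $\varepsilon$ and $\delta$ exist. Write $h=|\mathrm Du|_1$ and $M=\sup_{\{d\le3\delta\}}h$, which is finite. Fix $L>M+1$ so large that $G\subset\mathbb B_L$ and
$$
(L-M-\varepsilon)\,\varepsilon>\delta^{-2}. \tag{3.5}
$$
Define Lipschitz functions $\lambda$ on $\mathbb R^n$ and $\mu$ on $[0,\infty)$ by
$$
\lambda(x)=\begin{cases}\max\{L,|x|\}&\text{if }d(x)\le2\delta,\\ L\,(3-d(x)/\delta)_+&\text{if }d(x)\ge2\delta,\end{cases}
\qquad
\mu(t)=\begin{cases}0&\text{if }t\le\delta,\\ L\big(1-(2-t/\delta)^2\big)&\text{if }\delta\le t\le2\delta,\\ L\,(3-t/\delta)_+&\text{if }t\ge2\delta.\end{cases}
$$
Below, $\mu$ and $\mu'$ are always evaluated at $d$. Since $|\nabla d|=1$ almost everywhere in $G$, the level sets $\{d=t\}$ with $t>0$ are negligible.

The function $\lambda$ vanishes near $S$, so $V=\lambda u$ is Lipschitz. It equals $x$ outside a compact set, and $|\mathrm DV|_1\le|\nabla\lambda|+\lambda h$. Lemma 3.2 provides $w\neq0$ with
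$$
\int_{\mathbb R^n}|\nabla w|^2+\big(\lambda^2-|\nabla\lambda|-\lambda h\big)w^2\,\mathrm dx\le0. \tag{3.6}
$$

The function $\mu w^2$ is non-negative, belongs to $\mathrm W^{1,1}$, and has compact support in $\{0<d<4\delta\}$. By mollification it is an admissible test function in (3.1). This gives
$$
\int(h+\varepsilon)\mu w^2\le\int\mu'w^2+2\mu w\,\nabla d\cdot\nabla w\le\int(\mu'+\mu^2)w^2+\int_{\{d<3\delta\}}|\nabla w|^2 .
$$
Combining this with (3.6), we obtain
$$
\int_{\{d\ge3\delta\}}|\nabla w|^2\,\mathrm dx+\int_{\mathbb R^n}Q\,w^2\,\mathrm dx\le0, \tag{3.7}
$$
where
$$
Q=\lambda^2-\mu^2-|\nabla\lambda|-\mu'-(\lambda-\mu)h+\varepsilon\mu .
$$
We check the sign of $Q$ almost everywhere in four regions.

- On $\{d<\delta\}$ we have $\mu=\mu'=0$ and $|\nabla\lambda|\le1$. Hence $Q\ge\lambda(\lambda-M)-1>0$.
- On $\{\delta<d<2\delta\}$ put $q=2-d/\delta\in(0,1)$. Then $\lambda=L$, $\mu=L(1-q^2)$, $\mu'=2Lq/\delta$ and $\lambda^2-\mu^2\ge L^2q^2$. By (3.5),
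$$
Q\ge L\big[(L-M-\varepsilon)q^2-2q/\delta+\varepsilon\big]>0 .
$$
- On $\{2\delta<d<3\delta\}$ we have $\lambda=\mu$ and $|\nabla\lambda|=-\mu'$. Hence $Q=\varepsilon\mu>0$.
- On $\{d>3\delta\}$ we have $Q=0$.

Now (3.7) shows that $w=0$ almost everywhere on $\{d<3\delta\}$ and that $\nabla w=0$ almost everywhere on $\{d\ge3\delta\}$. Thus $w$ is constant on $\mathbb R^n$, and therefore zero. This is a contradiction. ∎

## 4. Lower bounds

### 4.1. Merging construction

The next statement is the $n$-dimensional counterpart of (1.3). We write $\omega_n=\mathcal L^n(\mathbb B)$, and we use the basic theory of sets of finite perimeter as presented in [23].

**Proposition 4.1** (Merging for the perimeter). *Let $u\in\mathcal R$, and let $K$ be a finite union of closed balls whose interior contains the singular set of $u$. Let $\rho>0$ satisfy $\omega_n\rho^n\ge\mathcal L^n(K)$, and let $\varepsilon>0$. Then there is a bounded set $E\supset K$ of finite perimeter such that $\mathcal L^n(E)=\omega_n\rho^n$ and*
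$$
\operatorname{Per}(E)\le\operatorname{Per}(K)+\int_{E\setminus K}\big(|\mathrm Du|_1+\varepsilon\big)\,\mathrm dx. \tag{4.1}
$$

We first describe the sets that cannot be expanded locally. For a measurable set $E$, its *essential interior* is the open set
$$
G=\{x:\mathcal L^n(\mathbb B_s(x)\setminus E)=0\text{ for some }s>0\}.
$$
It satisfies $\mathcal L^n(G\setminus E)=0$.

**Lemma 4.2** (Frozen sets). *Let $E$ be a bounded set of finite perimeter with essential interior $G\neq\varnothing$, and put $d=\operatorname{dist}(\cdot,\mathbb R^n\setminus G)$. Let $H$ be continuous in a neighbourhood of $\partial G$. Assume that, for some $s_0>0$,*
$$
\operatorname{Per}(E\cup U)\ge\operatorname{Per}(E)+\int_{U\setminus E}H\,\mathrm dx \tag{4.2}
$$
*whenever $y\in\partial G$ and $U\subset\mathbb B_{s_0}(y)$ has finite perimeter. Then for every $\varepsilon>0$ there is $\delta>0$ such that $-\Delta d\ge H-\varepsilon$ in the sense of distributions in $\{0<d<\delta\}$.*

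*Proof of Lemma 4.2.* The argument is a standard comparison with barriers.

*Step 1. Barriers.* Let $y\in\partial G$, and let $\varphi$ be smooth near $y$ with $\varphi(y)=0$ and $\nabla\varphi(y)\ne0$. Assume that $\{\varphi>0\}\subset G$ near $y$. We claim that
$$
-\operatorname{div}\Big(\frac{\nabla\varphi}{|\nabla\varphi|}\Big)(y)\ge H(y). \tag{4.3}
$$
Suppose not. Put $\tilde\varphi=\varphi-|x-y|^4$ and $z=-\nabla\tilde\varphi/|\nabla\tilde\varphi|$. Choose $s<s_0$ so small that, in a neighbourhood of $\overline{\mathbb B_s(y)}$, the field $z$ is smooth, $\operatorname{div}z<H$, and $\{\varphi>0\}\subset G$. Let
$$
U=\{x\in\mathbb B_s(y):\tilde\varphi(x)>-(s/2)^4\}.
$$
Points of $U\setminus\mathbb B_{s/2}(y)$ satisfy $\varphi>0$ and so lie in $G$. Hence $U\setminus E\subset\mathbb B_{s/2}(y)$ up to a null set. Moreover $\mathcal L^n(U\setminus E)>0$, because $U$ is a neighbourhood of $y\notin G$.

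Take $\zeta\in\mathrm C_c^1(\mathbb B_s(y);[0,1])$ equal to $1$ near $\overline{\mathbb B_{s/2}(y)}$. The field $z$ has unit length and is the outer normal of $U$ on $\partial U\cap\mathbb B_s(y)$. The Gauss–Green formula gives
$$
\begin{aligned}
\int_{U\setminus E}\operatorname{div}z&=\int_U\operatorname{div}(\zeta z)-\int_{U\cap E}\operatorname{div}(\zeta z)\\
&\ge\int\zeta\,\mathrm d|\mathrm D\mathbf 1_U|-\int\zeta\,\mathrm d|\mathrm D\mathbf 1_{U\cap E}|=\operatorname{Per}(U)-\operatorname{Per}(U\cap E).
\end{aligned}
$$
The last equality holds because the two perimeter measures agree outside $\overline{\mathbb B_{s/2}(y)}$. Since $\operatorname{Per}(E\cup U)+\operatorname{Per}(E\cap U)\le\operatorname{Per}(E)+\operatorname{Per}(U)$, we conclude that
$$
\operatorname{Per}(E\cup U)-\operatorname{Per}(E)\le\int_{U\setminus E}\operatorname{div}z<\int_{U\setminus E}H .
$$
This contradicts (4.2) and proves (4.3).

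*Step 2. The distance function.* The function $d$ is locally semiconcave in $G$. By Alexandrov's theorem [10, Ch. 6], it has a second-order Taylor expansion at almost every $x_0\in G$, with a symmetric Hessian $N(x_0)$. Furthermore, $N$ is the density of the measure $\mathrm D^2d$, and the singular part of this measure is non-positive. In particular, $-\Delta d\ge-\operatorname{tr}N$ in the sense of distributions in $G$.

Fix such a point $x_0$, and let $y\in\partial G$ satisfy $|x_0-y|=d(x_0)$. Then $e=\nabla d(x_0)=(x_0-y)/d(x_0)$. As $d$ is affine on the segment $[y,x_0]$, we have $N(x_0)e\cdot e=0$. For $\tau>0$ put
$$
\varphi(x)=e\cdot(x-y)+\tfrac12\big(N(x_0)-\tau I\big)(x-y)\cdot(x-y).
$$
Since $d$ is $1$-Lipschitz, for $x$ near $y$ we have
$$
d(x)\ge d(x+x_0-y)-d(x_0)\ge\varphi(x).
$$
Thus $\{\varphi>0\}\subset G$ near $y$, and (4.3) gives $-\operatorname{tr}N(x_0)+(n-1)\tau\ge H(y)$. Letting $\tau\to0$, we obtain $-\operatorname{tr}N(x_0)\ge H(y)$.

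Finally, $\partial G$ is compact, so $H(y)\ge H(x_0)-\varepsilon$ as soon as $d(x_0)<\delta$ with $\delta$ small enough. ∎

*Proof of Proposition 4.1.* Write $h=|\mathrm Du|_1$ and $v=\omega_n\rho^n$. We may assume that $\varepsilon\le n/(4\rho)$. Choose $R$ such that $K\subset\mathbb B_R$ and $h\le n/(4\rho)$ outside $\mathbb B_R$.

*Step 1. Expansion and merging.* We minimise
$$
\mathcal F(E)=\operatorname{Per}(E)-\int_{E\setminus K}(h+\varepsilon)\,\mathrm dx
$$
among sets with $K\subset E\subset\mathbb B_{R+5\rho}$ and $\mathcal L^n(E)\le v$. The set $K$ is admissible, and $h$ is bounded outside $K$. By compactness and lower semicontinuity of the perimeter, there is a minimiser $E$. The inequality $\mathcal F(E)\le\mathcal F(K)$ is exactly (4.1). It remains to show that $\mathcal L^n(E)=v$.

*Step 2. Confinement.* Let $m(t)=\mathcal L^n(E\setminus\mathbb B_t)$. For almost every $t>R$,
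$$
\operatorname{Per}(E\cap\mathbb B_t)+\operatorname{Per}(E\setminus\mathbb B_t)=\operatorname{Per}(E)-2m'(t).
$$
Comparing $E$ with $E\cap\mathbb B_t$ gives $\operatorname{Per}(E)-\operatorname{Per}(E\cap\mathbb B_t)\le\frac n{2\rho}m(t)$. By the isoperimetric inequality and the bound $m\le v$,
$$
n\omega_n^{1/n}m^{1-1/n}\le\operatorname{Per}(E\setminus\mathbb B_t)\le-2m'+\frac n{2\rho}m\le-2m'+\frac n2\,\omega_n^{1/n}m^{1-1/n}.
$$
Hence $-(m^{1/n})'\ge\omega_n^{1/n}/4$ almost everywhere on $\{t>R:m(t)>0\}$. It follows that $m(R+4\rho)=0$.

*Step 3. Termination.* Suppose that $\mathcal L^n(E)<v$, and let $G$ be the essential interior of $E$. Then $G$ contains the singular set $S$, so $H=h+\varepsilon$ is continuous near $\partial G$. By Step 2, $\partial G\subset\overline{\mathbb B_{R+4\rho}}$.

Choose $s_0<\rho$ with $\omega_ns_0^n\le v-\mathcal L^n(E)$. For $y\in\partial G$ and $U\subset\mathbb B_{s_0}(y)$ of finite perimeter, the set $E\cup U$ is admissible in Step 1. Minimality of $E$ therefore yields (4.2). By Lemma 4.2, for all small $\delta>0$,
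$$
-\Delta d\ge h+\varepsilon/2\quad\text{in }\{0<d<4\delta\},
$$
and we may take $\delta$ so small that $d>4\delta$ on $S$. This contradicts Proposition 3.1. Hence $\mathcal L^n(E)=v$. ∎

### 4.2. Truncated energies

*Proof of Theorem 1.3.* Let $\kappa>0$ and $\rho=(n-1)/\kappa$. We first show that every $u\in\mathcal R$ satisfies
$$
\int_{\mathbb R^n\setminus\mathbb B_r}(|\mathrm Du|_1-\kappa)_+\,\mathrm dx\ge\int_{\mathbb R^n\setminus\mathbb B_r}\Big(\frac{n-1}{|x|}-\kappa\Big)_+\mathrm dx. \tag{4.4}
$$
If $\rho\le r$, the right-hand side vanishes. Otherwise, let $K$ be the union of $\overline{\mathbb B_r}$ and of the closed balls of small radius $s$ centred at the singularities of $u$. Then $\operatorname{Per}(K)\le\operatorname{Per}(\mathbb B_r)+Cs^{n-1}$.

Let $E$ be given by Proposition 4.1. The isoperimetric inequality gives $\operatorname{Per}(E)\ge\operatorname{Per}(\mathbb B_\rho)$, and also $\mathcal L^n(E\setminus K)\le\mathcal L^n(\mathbb B_\rho\setminus\mathbb B_r)$. The left-hand side of (4.4) is therefore at least
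$$
\int_{E\setminus K}(|\mathrm Du|_1-\kappa)\,\mathrm dx\ge\operatorname{Per}(\mathbb B_\rho)-\operatorname{Per}(\mathbb B_r)-Cs^{n-1}-(\kappa+\varepsilon)\,\mathcal L^n(\mathbb B_\rho\setminus\mathbb B_r).
$$
Since
$$
\operatorname{Per}(\mathbb B_\rho)-\operatorname{Per}(\mathbb B_r)=\int_{\mathbb B_\rho\setminus\mathbb B_r}\frac{n-1}{|x|}\,\mathrm dx,
$$
we obtain (4.4) by letting $s,\varepsilon\to0$.

The integrand $A\mapsto(|A|_1-\kappa)_+$ is Lipschitz, so Lemma 2.4 extends (4.4) to all $u\in\mathcal A$. For such $u$, both sides are finite and the two integrands agree outside $\mathbb B$. Subtracting the integrals over $\mathbb R^n\setminus\mathbb B$ proves the theorem for $\kappa>0$. The case $\kappa=0$ follows by monotone convergence. ∎

## 5. Universality of the vortex map

### 5.1. Minimality and uniqueness

For $u\in\mathcal A$, Theorem 1.3 says that the deficit
$$
\Gamma_u(r,\kappa)=\int_{\mathbb B\setminus\mathbb B_r}(|\mathrm Du|_1-\kappa)_+-(|\mathrm Du_{\mathrm V}|_1-\kappa)_+\,\mathrm dx
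$$
is non-negative. Since $|\mathrm Du_{\mathrm V}|_1\ge n-1$ in $\mathbb B$, we also have
$$
\Gamma_u(r,\kappa)\ge\Gamma_u(r,0)\quad\text{for }0\le\kappa\le n-1. \tag{5.1}
$$
Uniqueness will follow from the rigidity of $\Gamma_u(0,0)$.

**Lemma 5.1.** *If $u_j\in\mathcal A$ and $\Gamma_{u_j}(0,0)\to0$, then $u_j\to u_{\mathrm V}$ in $\mathrm L^1(\mathbb B)$.*

*Proof of Lemma 5.1.* By the divergence theorem,
$$
\int_{\mathbb B}\operatorname{tr}\mathrm Du_j\,\mathrm dx=\mathcal H^{n-1}(\mathbb S^{n-1})=\int_{\mathbb B}|\mathrm Du_{\mathrm V}|_1\,\mathrm dx .
$$
Hence $\int_{\mathbb B}(|\mathrm Du_j|_1-\operatorname{tr}\mathrm Du_j)\to0$, and $(u_j)$ is bounded in $\mathrm W^{1,1}(\mathbb B)$.

For $A$ as in (2.1), the matrix $P=\sum_i\sigma_i\,\xi_i\otimes\xi_i$ is symmetric and non-negative, and
$$
|A-P|^2=\sum_i\sigma_i^2|\eta_i-\xi_i|^2\le2|A|_1\big(|A|_1-\operatorname{tr}A\big).
$$
By the Cauchy–Schwarz inequality, the distance from $\mathrm Du_j$ to the cone of symmetric non-negative matrices tends to zero in $\mathrm L^1(\mathbb B)$. Outside $\mathbb B$ this distance vanishes.

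By Rellich's theorem, every subsequence has a further subsequence converging in $\mathrm L^1_{\mathrm{loc}}(\mathbb R^n)$ to a map $u$. This map satisfies $|u|=1$, equals $u_{\mathrm V}$ outside $\mathbb B$, and has a symmetric non-negative distributional derivative. Thus $u=\nabla\phi$ with $\phi$ convex and $1$-Lipschitz, and we may normalise $\phi(x)=|x|$ for $|x|\ge1$.

At almost every $x$, the gradient $e=\nabla\phi(x)$ exists and is a unit vector. Convexity and the Lipschitz bound give $\phi(x+te)=\phi(x)+t$ for all $t\ge0$. For large $t$ this reads $|x+te|=\phi(x)+t$. Squaring and comparing constant terms yields $\phi(x)^2=|x|^2$. Since $\phi$ is continuous and $\mathbb R^n\setminus\{0\}$ is connected, $\phi(x)=|x|$ everywhere. Hence $u=u_{\mathrm V}$. ∎

*Proof of Theorem 1.2.* Let $\nu$ be given by Lemma 2.2. As $\theta$ is non-negative and non-decreasing, there is a non-negative Radon measure $\alpha$ on $[0,1)$ with $\theta(|x|)=\alpha([0,|x|))$ for almost every $x\in\mathbb B$. We apply (2.2) to $\mathrm Du$, its equality case to $\mathrm Du_{\mathrm V}$, and Tonelli's theorem. This gives, in $[0,\infty]$,
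$$
\int_{\mathbb B}\theta(|x|)W(\mathrm Du)\,\mathrm dx\ge\int_{\mathbb B}\theta(|x|)W(\mathrm Du_{\mathrm V})\,\mathrm dx+\iint\Gamma_u(r,\kappa)\,\mathrm d\alpha(r)\,\mathrm d\nu(\kappa). \tag{5.2}
$$
Since $\Gamma_u\ge0$, this proves (1.2).

By (5.1) and (2.3), the last term in (5.2) is at least
$$
\frac{W(\Pi)-W(0)}{n-1}\int_{[0,1)}\Gamma_u(r,0)\,\mathrm d\alpha(r). \tag{5.3}
$$
Suppose that equality holds in (1.2) under the additional assumptions of the theorem. Then $\Gamma_u(r,0)=0$ for $\alpha$-almost every $r$. The function $r\mapsto\Gamma_u(r,0)$ is continuous, and $0$ lies in the support of $\alpha$ because $\theta>0$ on $(0,1)$. Hence $\Gamma_u(0,0)=0$. Lemma 5.1, applied to a constant sequence, gives $u=u_{\mathrm V}$. ∎

*Proof of Theorem 1.1.* Apply Theorem 1.2 with $\theta=1$ and $W(A)=|A|^p$, and integrate $|\mathrm Du_{\mathrm V}|^p=(n-1)^{p/2}|x|^{-p}$ in polar coordinates. ∎

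### 5.2. Further consequences

Almost minimisers converge to the vortex map even when the integrands do not converge.

**Proposition 5.2.** *Let $(W_j)$ be isotropic convex integrands with $\int_{\mathbb B}W_j(\mathrm Du_{\mathrm V})<\infty$ and $\inf_j\big(W_j(\Pi)-W_j(0)\big)>0$. If $u_j\in\mathcal A$ and*
$$
\int_{\mathbb B}W_j(\mathrm Du_j)\,\mathrm dx-\inf_{u\in\mathcal A}\int_{\mathbb B}W_j(\mathrm Du)\,\mathrm dx\to0,
$$
*then $u_j\to u_{\mathrm V}$ in $\mathrm L^1(\mathbb B)$ and $\int_{\mathbb B}|\mathrm Du_j|_1\to\int_{\mathbb B}|\mathrm Du_{\mathrm V}|_1$.*

*Proof of Proposition 5.2.* For $\theta=1$, the measure $\alpha$ is the Dirac mass at $0$. Thus (5.2) and (5.3) give $\Gamma_{u_j}(0,0)\to0$, and Lemma 5.1 applies. ∎

The planar result of [17] gives the stronger $\mathrm W^{1,1}$ convergence, for integrands approaching the Dirichlet integrand.

*Remark 5.3 (Cylindrical vortices).* Let $m>n$, write $x=(x',x'')\in\mathbb R^n\times\mathbb R^{m-n}$, and let $f\ge0$ be convex and non-decreasing. Then $x'/|x'|$ minimises $\int f(|\mathrm Du|)$ among $\mathrm W^{1,1}$ maps from the unit ball of $\mathbb R^m$ to $\mathbb S^{n-1}$ with the same trace. To see this, bound $|\mathrm Du|$ from below by $|\mathrm D_{x'}u|$ and apply Theorem 1.2, after scaling, on almost every slice $\{x''=\text{const}\}$. For integer powers, see [8].

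*Remark 5.4 (Rearrangement-invariant norms).* By Theorem 1.2, $\int_{\mathbb B}(|\mathrm Du|-\kappa)_+\ge\int_{\mathbb B}(|\mathrm Du_{\mathrm V}|-\kappa)_+$ for all $u\in\mathcal A$ and $\kappa\ge0$. This means that $|\mathrm Du|$ majorises $|\mathrm Du_{\mathrm V}|$ in the sense of Hardy, Littlewood and Pólya. Consequently $u_{\mathrm V}$ minimises every rearrangement-invariant Banach function norm of $|\mathrm Du|$ [20, Ch. 2, §4]. This includes the Marcinkiewicz norm $\sup_{E\subset\mathbb B}\mathcal L^n(E)^{1/n-1}\int_E|\mathrm Du|$ at the critical exponent $n$, where the $n$-energy of every competitor is infinite.
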